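# The cubic term saturates the logarithmic slow-down for 1D Klein–Gordon equations with a threshold resonance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lindblad, Lührmann, Schlag and Soffer showed that a threshold resonance and a localized quadratic term slow the decay of one-dimensional Klein–Gordon waves to $t^{-1/2}\log t$. They asked what happens when a non-localized cubic term is added. We treat every non-generic Schwartz potential without bound states, with no parity or non-resonance assumption. Small solutions decay like $t^{-1/2}$ for all time if the cubic term is focusing, or defocusing above an explicit threshold. The logarithmic growth is replaced by an explicit bounded oscillation. If the potential reflects at zero energy, the threshold mode is also damped like $(\log t)^{-1/4}$.

## 1. Introduction

We study real solutions of
$$(\partial_t^2+H+1)u=\alpha(x)u^2+\beta(x)u^3,\qquad H=-\partial_x^2+V,\tag{1.1}$$
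whose data have size $\varepsilon=\|\langle x\rangle u(0)\|_{H^2}+\|\langle x\rangle u_t(0)\|_{H^1}$. We assume:

- $V$, $\alpha$ and $\beta-\beta_0$ are real Schwartz functions, and $\beta_0\neq0$;
- $H$ has no eigenvalues and is non-generic, that is, $H\varphi=0$ has a bounded solution $\varphi\ne0$.

### Previous results

For $\beta=0$, the main theorem of [1] (see [2] for $V=0$) gives $\|u(t)\|_\infty\lesssim\varepsilon t^{-1/2}\log t$. The logarithm occurs on the rays $x=\pm\frac{\sqrt3}2t$ in the *resonant case*, where the distorted Fourier transform $\widetilde{\mathcal F}[\alpha\varphi^2]$ is nonzero at $\sqrt3$ or $-\sqrt3$. Remark (iv) after that theorem poses the problem of adding $\beta_0u^3$ for general non-generic potentials without bound states and without parity. It notes that this is open even for $\alpha=0$.

The global results I know for non-localized nonlinearities all avoid the resonant interaction. They assume $V=0$ and $\hat\alpha(\pm\sqrt3)=0$ [2], or genericity or parity [3, 4], or they use the sine-Gordon null structure [5, 6].

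In a resonant case, Lührmann and Schlag [7] proved the bound $\varepsilon t^{-1/2}\log t$ for $t\le\exp(c\varepsilon^{-1/3})$, for even perturbations of the cubic Klein–Gordon soliton. Palacios and Pusateri [8] obtained averaged local energy bounds up to $\exp(c\varepsilon^{-4/3+})$.

For the cubic Schrödinger equation, global decay is known when $|\varphi(+\infty)|=|\varphi(-\infty)|$ [9]. For general non-generic potentials it is known up to time $\exp(c\varepsilon^{-2})$ [10].

### New results

By Sturm theory we may take $\varphi>0$. Put $m=\varphi^2$ and $m_\pm=m(\pm\infty)>0$, normalized by $m_++m_-=1$. Set
$$\nu_\pm=\tfrac32\beta_0m_\pm,\qquad \nu_0=m_+\nu_++m_-\nu_-\neq0,\qquad \kappa=m_+m_-(\nu_+-\nu_-)^2 .$$
The function $\psi_2=\varphi^{-1}(H-3+i0)^{-1}(\alpha\varphi^2)$ equals $\Gamma_\pm e^{-i\sqrt3|x|}$ near $\pm\infty$, up to Schwartz errors. Here $m_\pm|\Gamma_\pm|^2=\frac\pi6|\widetilde{\mathcal F}[\alpha\varphi^2](\mp\sqrt3)|^2$. Put $\Gamma=\max|\Gamma_\pm|$ and
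$$g_\pm=\frac{3\nu_\pm|\Gamma_\pm|^2}{\nu_0^2},\qquad 
\mathcal A_\pm(\Psi)=\Big[-\frac1{2\pi\nu_\pm}\log\Big(1-g_\pm\frac{\sin^2(\sqrt{1+g_\pm}\,\Psi)}{1+g_\pm}\Big)\Big]^{1/2},$$
continued analytically to $g_\pm\le-1$. Inside the light cone write
$$t=\rho\cosh y,\qquad x=\rho\sinh y,\qquad w=\sqrt\rho\,u/\varphi,\qquad \dot f=\rho\,\partial_\rho f .$$
The resonant rays are $y=\pm y_0$, where $\cosh y_0=2$.

**Theorem.** Let $K=\infty$ if $g_+,g_->-1$; this always holds when $\beta_0>0$ or $\Gamma=0$. Otherwise let $K$ be any positive number. Put $T_\varepsilon=\exp(K\varepsilon^{-2})$. There are $\varepsilon_0,c,C,\rho_*>0$ such that the following hold for $\varepsilon\le\varepsilon_0$.

**(a)** For $|t|<T_\varepsilon$,
$$\|u(t)\|_{L^\infty}\le C\langle t\rangle^{-1/2}\big(\varepsilon+\Gamma\min\{1,\varepsilon^2\log\langle t\rangle\}\big).$$

**(b)** On $[\rho_*,T_\varepsilon)$ there is a function $A=O(\varepsilon)$ such that $w(\rho,0)=2\operatorname{Re}(e^{i\rho}A)+O(\kappa|A|^5+\varepsilon\rho^{-c})$ and
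$$\dot A=-i\nu_0|A|^2A-\kappa\big(3\log2+\tfrac{i\pi}2\big)|A|^4A+O(\kappa|A|^6+\varepsilon\rho^{-c}).\tag{1.2}$$

**(c)** For $\rho_*^2\le\rho<T_\varepsilon$ and $0\le\rho-\rho'\le\sqrt\rho$, we have $w(\rho',\pm y_0)=2\operatorname{Re}(e^{i\rho'}v_\pm(\rho))+O(\varepsilon)$, where
$$|v_\pm(\rho)|=\mathcal A_\pm(\Psi_\pm(\rho))+O(\varepsilon),\qquad \Psi_\pm(\rho)=|\nu_0|\int_{\rho_*}^{\sqrt\rho}\big(|A|^2+O(\kappa|A|^4)\big)\frac{ds}s .$$

**(d)** If $K=\infty$ and $y\notin\{0,\pm y_0\}$, there is $v_\infty(y)$ such that
$$w(\rho,y)=2\operatorname{Re}\big(v_\infty e^{i\rho-i\nu_{\operatorname{sgn}y}|v_\infty|^2\log\rho}\big)+O_y(\rho^{-c}).$$

**Corollary.** Take data $\varepsilon(f_0,f_1)$ with $f_j$ Schwartz and $(\int\varphi f_0,\int\varphi f_1)\ne(0,0)$.

1. Suppose $g_\pm>-1$ and $\varepsilon$ is small. Then
$$\limsup_{\rho\to\infty}|v_\pm|=\Big(\frac{\log(1+g_\pm)}{2\pi\nu_\pm}\Big)^{1/2}+O(\varepsilon),\qquad \liminf_{\rho\to\infty}|v_\pm|=O(\varepsilon).$$
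If $\kappa=0$, then $|A|$ has a positive limit. If $\kappa>0$, then $|A(t)|\sim(12\kappa\log2\,\log t)^{-1/4}$.
2. If $\min g_\pm\le-1$, then $\sup_{t>0}\sqrt t\,\|u(t)\|_\infty\to\infty$ as $\varepsilon\to0$.

Thus $g_\pm>-1$ is necessary and sufficient for (a) to hold for all time. The logarithmic law of [1] is the linear part of $\mathcal A_\pm$, and it is visible for $\varepsilon^{-1}\ll\log t\ll\varepsilon^{-2}$. The case $\alpha=0$ solves the pure cubic problem of [1].

The theorem has two limits of scope. Unlike [1], which projects eigenvalues away, it excludes them, so it does not cover the soliton problem of [7]. When $\min g_\pm\le-1$, it says nothing beyond the times $\exp(K\varepsilon^{-2})$.

### Method and credit

We subtract an explicit outgoing wave and bound the Lorentz boost of the remainder at the critical rate $t^{1/4}$ (§§3–6). The amplitude is then frozen away from three rays (§7). At $y=0$ we expand to second order (§8). At $y=\pm y_0$ we use the Zakharov–Shabat connection [15] and the Landau–Zener formula [16] (§9).

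The analysis along rays goes back to [12, 13], and our averages are related to the wave packets of [14]. Darboux transforms are used for such problems in [5, 7]. An $L^{4/3}_t$ bound like the one in Lemma 2 appears in [10]. That a logarithmic phase can detune a time resonance is remarked, for an internal mode, in [11].

## 2. Linear estimates

By time reversal we take $t\ge0$. Put $U=u/\varphi$, $p=\varphi'/\varphi$, $a=\alpha\varphi$ and $b=\beta m$. Then $p,a,b'$ are Schwartz, and
$$PU:=U_{tt}+U-m^{-1}(mU_x)_x=aU^2+bU^3 .\tag{2.1}$$
For small data the conserved energy has positive density. Hence $U$ is global, $\|U\|_\infty\lesssim\varepsilon$, and its energy on every slice and hyperboloid is $O(\varepsilon^2)$.

Let $Z=t\partial_x+x\partial_t=\partial_y$ and $\tilde Pz=z_{tt}+z-(m^{-1}(mz)_x)_x$. A direct computation gives
$$\tilde P\partial_x=\partial_xP,\qquad \tilde PZ=ZP-2(xp)'\partial_t .\tag{2.2}$$
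Let $\Sigma_\rho$ be the hyperboloid $t^2-x^2=\rho^2$, with the norm of $L^2(dx)$. Let $\Omega_\rho$ be the part of $\{t\ge0\}$ below it. The multiplier $2mz_t$ for $\tilde P$ gives the energy
$$E_\rho[z]^2=\int_{\Sigma_\rho}m\Big(z^2+\frac{\rho^2}{t^2}z_t^2+\big(m^{-1}(mz)_x+\tfrac xtz_t\big)^2\Big)dx,$$
and $|\partial_\rho E_\rho|\lesssim\|\tilde Pz\|_{\Sigma_\rho}$. We also use
$$Y_\rho[z]=\sup_x\langle x\rangle^{-1/2}\|(mz)(\cdot,x)-(mz)(\cdot,-x)\|_{L^2(0,\rho)} .$$

**Lemma 1.** Let $\varepsilon$ be small and $\rho_0\ge2$ arbitrary. In $\Omega_{\rho_0}$, with constants depending on $\rho_0$, we have $|U|\lesssim\varepsilon\langle t\rangle^{-1/2}$ and $\|U\|_{L^2_tL^\infty_x}\lesssim\varepsilon$. The energy norm of $ZU$ on time slices and hyperboloids there is $O(\varepsilon)$.

*Proof.* Work in $\{|x|\ge t-\rho_0\}\supset\Omega_{\rho_0}$ with the weight $\varpi=|x|-t+\rho_0+1$. The weighted energy identity for $Pf=G$ bounds
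$$[f]^2:=\|\varpi^{1/2}(f,\partial f)\|_{L^\infty L^2}^2+\|(f,\,f_t+\operatorname{sgn}(x)f_x)\|_{L^2L^2}^2$$
by the data and $\iint\varpi|Gf_t|$. Using the nonlinear conserved density instead gives $[U]\lesssim\varepsilon$. Hence $\|\varpi^{1/2}U^2\|_{L^2L^\infty}\lesssim\varepsilon^2$ by Sobolev's inequality.

So the coefficient in $PU_t=(2aU+3bU^2)U_t$ lies in $\varpi^{-1/2}L^2L^\infty$. Subdividing time gives $[U_t]\lesssim\varepsilon$. Therefore $U,U_x\in L^2L^2$ and $\|U\|_{L^2L^\infty}\lesssim\varepsilon$.

The coefficient now lies in $L^1L^\infty$. By (2.2) and Gronwall's inequality, the energy of $ZU$ on slices, hyperboloids and null rays is $O(\varepsilon^2)$. Likewise $\int U_t^2dt\lesssim\varepsilon^2\langle r\rangle^{-2}$ on the ray $x=t+r$, $r\ge0$.

Inside the cone use $tU^2\lesssim\|U\|_{\Sigma_\rho}^2+\|ZU\|_{\Sigma_\rho}^2$. On the ray $x=t+r$, integrate $(\partial_t+\partial_x)(tU^2)$ and use $t(\partial_t+\partial_x)U=ZU-rU_t$. The left side is symmetric. ∎

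**Lemma 2.** Let $\tilde Pz=G_1+G_2+G_3$ in $\Omega_R$, with $G_2=0$ in $\Omega_2$. Put $G_3^\circ(t)=\int G_3\,dx$. Then
$$E_R[z]+Y_R[z]\lesssim\|(z,z_t)(0)\|_{H^1\times L^2}+\|G_1\|_{L^1L^2}+\int_2^R\|G_2\|_{\Sigma_\rho}d\rho+\|\langle x\rangle^2G_3\|_{L^2L^2}+\|G_3^\circ\|_{L^{4/3}(0,R)} .$$

*Proof.* **Resolvent bounds.** Let $\operatorname{Im}\xi\ge0$ and $\xi\neq0$. If $-m^{-1}(mf')'=\xi^2f$, the functions $f\pm f'/(i\xi)$ solve a system with diagonal $\pm i\xi$ and a perturbation of size $O(|p|)\in L^1$. So the Jost solutions satisfy $|f_\pm|+|f_\pm'/\xi|\lesssim|e^{\pm i\xi x}|$ on all of $\mathbb R$.

Their Wronskian is a constant times $\xi/T(\xi)$. The transmission coefficient satisfies $|T|\le1$ in the upper half-plane, because there are no eigenvalues [17]. Hence the resolvent applied to $G$ obeys $|\xi|\|f\|_\infty+\|f'\|_\infty\lesssim\|G\|_1$.

Replacing $m$ by $1/m$ treats $\tilde P$. For the retarded solution at time frequency $\omega$, with $\xi^2=\omega^2-1$, we get
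$$|\xi|\,\|\hat z\|_\infty+\|(m\hat z)'\|_\infty\lesssim\|\hat G\|_1 .\tag{2.3}$$
In particular the odd part of $m\hat z$ is $O(\min\{|x|,|\xi|^{-1}\}\|\hat G\|_1)$. If $G$ has mean zero in $x$, write it as a derivative and use (2.2). This gives $\langle\xi\rangle\|\hat z\|_\infty\lesssim\|\langle x\rangle^2\hat G\|_2$.

**The source $G_3$.** In $\Omega_R\cap\{t>R\}$ we have $t-R\le|x|$, so that part of $G_3$ is of type $G_1$. Split the rest into a mean-zero part and $G_3^\circ$ times a fixed bump.

The energy produced by a source $G$ is $2\iint mGz_t$. Plancherel's theorem now bounds $E^2+Y^2$ for the two parts by
$$\|\langle x\rangle^2G_3\|_{L^2L^2}^2\quad\text{and}\quad\int(1+|\xi|^{-1})|\widehat{G_3^\circ}|^2d\omega .$$
Near $\omega=\pm1$ we have $|\xi|^{-1}\simeq|\omega\mp1|^{-1/2}$, and $L^{4/3}\subset\dot H^{-1/4}$. This gives the claim for $G_3$.

**The other terms.** For these the bound on $E_R$ is the energy inequality. To bound $Y_R$, pair the equation with the advanced solution $z^*$ whose source is $f(t)$ times the difference of the Dirac masses at $\pm x_0$. By (2.3) its energy is at most
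$$C\int|\omega|\min\{|x_0|,|\xi|^{-1}\}|\hat f|^2d\omega\lesssim\langle x_0\rangle\|f\|_2^2 .$$
The same bound holds on $\Sigma_\rho$, because $z^*$ there only sees $f\,1_{t^2\ge\rho^2+x_0^2}$. Duality finishes the proof. ∎

## 3. The outgoing wave and the bootstrap

Write $D=\rho^{-1/2}\partial_y$, $\Delta_hf=f(y+h)-f(y)$, and
$$\|f\|=\rho^{1/4}\|f\|_{L^2(\cosh y\,dy)}=\rho^{-1/4}\|f\|_{\Sigma_\rho},\qquad \|f\|_*=\sup_y\sqrt{\cosh y}\,|f| .$$
On a given region, $f\in S^\infty$ means that all $(\sqrt\rho\,\partial_\rho)^jD^lf$ are bounded. Similarly, $f\in S^2$ means that they are all bounded in $\|\cdot\|$. Thus $S^2\subset S^\infty$.

Fix $0\le\phi\in C_c^\infty(\frac12,1)$ with $\int\phi=1$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,10]$ and $\chi=1$ on $[20,\infty)$. Let $\chi_0\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$.

**Envelopes.** Let $m_\infty=m_\pm$ and $\nu=\nu_\pm$ for $\pm y>0$, and put $\mu=m/m_\infty$. Let $L=m_\infty^{-1}\partial_ym_\infty\partial_y$, which is self-adjoint in $L^2(m_\infty dy)$. The map
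$$f\mapsto\big(m_+f(y)+m_-f(-y),\ f(y)-f(-y)\big),\qquad y>0,\tag{3.1}$$
turns $L$ into the Neumann and Dirichlet Laplacians.

Let $\Pi_N$ act on the even and odd extensions of these two components by convolution with $\frac N2\phi(N|y|)$. It commutes with $L$ and preserves constants. Its kernel is supported in $|y-y'|\le1/N$, is $O(N)$, and has Lipschitz constant $O(N^2)$. For $|y|\ge1/N$ it is ordinary convolution.

Put $Jf(\rho)=\int\phi(r)f(\rho-r\sqrt\rho)\,dr$, $\eta=1/50$ and $k=\rho^\eta$. Define
$$v=J\big(e^{-i\rho}\Pi_N(\mu w)\big)\big|_{N=k\sqrt\rho},\qquad \tilde v=\int\phi(r)\,v\big(\rho,y+\operatorname{sgn}(y)\tfrac r{\sqrt\rho}\big)dr,\qquad\gamma=J\tilde v,$$
$$\mathsf a(\rho,s)=\int\phi(r)\big[e^{-is'}w(s',0)\big]_{s'=s-r\sqrt\rho}\,dr,\qquad \mathsf a_0(\rho)=\mathsf a(\rho,\rho).$$

**The outgoing wave.** Put
$$\upsilon=y_0-|y|,\quad \lambda=\sqrt\rho\,\upsilon,\quad s=t-\tfrac2{\sqrt3}|x|=\tfrac{\rho\sinh\upsilon}{\sqrt3},\quad \Phi=2t-\sqrt3|x|=\rho\cosh\upsilon .$$
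Here $s$ is the time at which the wave was emitted. For $y>0$ define
$$\Theta=-2\nu\int_0^y\frac{|\gamma(\rho,y')|^2}{\sinh(y_0-y')}dy',\qquad B=\Gamma_+\chi(\lambda)\frac{\mathsf a(\rho,s)^2}{s}e^{i\Theta},$$
$$\mathcal U_+=Be^{i\Phi}(1+c_+e^{2i\rho}+c_-e^{-2i\rho}),\qquad c_+=\frac{-\nu\gamma^2}{2\rho(\cosh\upsilon+1)},\quad c_-=\frac{\nu\bar\gamma^2}{2\rho(\cosh\upsilon-1)} .$$
Define $\mathcal U_-$ symmetrically for $y<0$. The functions $\psi_1=\psi_2-\sum_\pm\chi(\pm x)\Gamma_\pm e^{-i\sqrt3|x|}$ and $\psi_0=\varphi^{-1}(H+1)^{-1}(\alpha\varphi^2)$ are Schwartz. Set
$$U_2=\chi\big(\tfrac\rho{100}\big)\Big[\sum_\pm\chi(\pm x)\,2\operatorname{Re}\mathcal U_\pm+\frac{\chi_0(y)}\rho\big(2\operatorname{Re}(\mathsf a_0^2e^{2it}\psi_1)+2|\mathsf a_0|^2\psi_0\big)\Big].$$
Finally, put $U_1=U-U_2$, $z_1=ZU_1$ and $w_j=\sqrt\rho\,U_j$. At time $\rho$, all these objects depend only on $w$ at earlier times.

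**Bootstrap hypotheses.** Let $\delta=C_1\varepsilon$. The constants $M,C_1\ge1$ are chosen in §10. For $2\le\rho\le R<T_\varepsilon$ assume:

- **(B1)** $\|w\|_*\le M$, and $|w|\le\sqrt\delta$ where $|\upsilon|\ge\frac14$;
- **(B2)** $|w(\rho,0)|+|w_\rho(\rho,0)|\le\delta$;
- **(B3)** $E_\rho[z_1]+Y_\rho[z_1]\le\delta\rho^{1/4}$.

From now on constants may depend on $M$ and $K$, but not on $R$, $C_1$ or $\varepsilon$, and $\varepsilon$ is as small as needed. The exponent $c>0$ may decrease from line to line. We call a term *negligible* if it has a Schwartz coefficient and lives where $|x|\ge\rho^c$. By the energy bounds such terms are $O(\delta\rho^{-\infty})$.

By (B1) and (B2), $\gamma\in S^\infty$ on each side of $y=0$, and $\mathsf a\in\delta S^\infty$. Hence for $j\le2$,
$$|\partial_\rho^jw_2|\lesssim\frac{\delta^2}{\langle\lambda\rangle},\qquad|\partial_\rho^jDw_2|\lesssim\delta^2,\qquad |\partial_{t,x}^jU_2|\lesssim\frac{\delta^2}t\ \text{ if }|y|\le1.1 .\tag{3.2}$$
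Also $\|Dw_1\|\lesssim\delta$ and $\|w\|\lesssim\delta\rho^{1/4}$. Consequently
$$\|\Delta_hw\|+\|\Delta_hw\|_*\lesssim\delta(\sqrt\rho\,|h|)^{1/2}\quad\text{for }\sqrt\rho\,|h|\lesssim1 .\tag{3.3}$$
For $|y|\le1$, $j=0,1$ and $r=|x|/\sqrt\rho$, we also get
$$|\partial_\rho^j(w(\rho,y)-w(\rho,0))|\lesssim\delta(\sqrt r+r),\qquad|z_1|\lesssim\delta\rho^{1/4},\qquad|U|+|U_t|\lesssim\delta t^{-1/2}\langle r\rangle .\tag{3.4}$$
On bounded ranges of $\rho$ we have $\|w\|_*\lesssim\delta$. So we may assume $\rho\ge\rho_*$, a large constant.

## 4. The envelope equation

**Lemma 3.** For $0\le\rho-\rho'\le\sqrt\rho$,
$$w(\rho')=2\operatorname{Re}(e^{i\rho'}v(\rho))+O(\delta k^{-1/2})\quad\text{in }\|\cdot\|\text{ and }\|\cdot\|_* ,\tag{4.1}$$
and $w_\rho(\rho,0)=-2\operatorname{Im}(e^{i\rho}v(\rho,0))+O(\delta k^{-1/2})$. Moreover $\|1_{|y|\le1}Dv\|\lesssim\delta$, and
$$\dot v+\frac i{2\rho}Lv+i\nu|v|^2v=\mathcal E,\qquad\|\mathcal E\|\lesssim\delta k^{-1/2}.\tag{4.2}$$

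*Proof.* Equation (2.1) reads
$$m(w_{\rho\rho}+w)=\frac{(mw_y)_y}{\rho^2}+\frac{mbw^3}\rho+\frac{maw^2}{\sqrt\rho}-\frac{mw}{4\rho^2}-\frac{xm'}\rho\Big(w_\rho-\frac w{2\rho}\Big).$$
Freeze $N\simeq k\sqrt\rho$ and put $W=\Pi_N(\mu w)$. Then
$$W_{\rho\rho}+W=f:=\frac{LW}{\rho^2}+\frac2{3\rho}\Pi_N(\nu w^3)+\frac{w(\rho,0)^2}{\sqrt\rho}\Pi_N(\mu a)+f_0,\qquad\|f_0\|\lesssim\delta k^3\rho^{-5/4}.$$
To bound $f_0$, use $\|\Pi_NF\|\lesssim\sqrt{k\rho}\,\|F\|_{L^1(dy)}$ for $F$ supported in $|y|\le1$. Each $\partial_y$ on the kernel costs $N$. There are three kinds of terms.

- The term $\rho^{-1/2}\mu a(w^2-w(\rho,0)^2)$ has $L^1$ norm $O(\delta\rho^{-7/4})$, by (3.4).
- In $\rho^{-2}\partial_y((m-m_\infty)w_y)$ we use $\|(m-m_\infty)w_y\|_{L^1}\lesssim\delta\rho^{-1/4}$.
- The remaining terms contribute $O(\delta k^{5/2}\rho^{-3/2})$.

It follows that $\|f\|+k^{-1}\|Df\|\lesssim\delta k^2\rho^{-3/4}$. By (3.3),
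$$\|W-w\|+\|W-w\|_*+\|N\partial_NW\|+\|\Pi_N(\nu w^3)-\nu w^3\|\lesssim\delta k^{-1/2}.$$
The jump of $\nu$ matters only for $|y|\le1/N$, where $|w|\lesssim\delta$.

Put $W_0=\frac12e^{-i\rho}(W-iW_\rho)$, so that $\partial_\rho W_0=-\frac i2e^{-i\rho}f$. Over a time $\sqrt\rho$, this function varies by $O(\delta k^{5/2}\rho^{-1/4})$ in both norms. Since $e^{-i\rho}W=W_0+e^{-2i\rho}\bar W_0$ and $Je^{-2i\rho}=O(\rho^{-\infty})$, we get $v=W_0$ up to the same error.

This proves (4.1), and with (3.4) the formula for $w_\rho$. The argument so far also works with $\eta$ doubled. The bound on $Dv$ follows from $\|Dw_1\|\lesssim\delta$, since on $|y|\le1$ the terms $w_2$ and $(\mu-1)w$ contribute $O(\delta k^{3/2}\rho^{-1/4})$.

The function $F=e^{-i\rho}W$ satisfies $2iF_\rho=e^{-i\rho}f-F_{\rho\rho}$. Under $J$, each time derivative gains $\rho^{-1/2}$. Iterating the identity gives
$$\dot v=\frac\rho{2i}J(e^{-i\rho}f)+O(\delta k^{-1/2}).$$
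By (4.1), the first two terms of $f$ give $-\frac i{2\rho}Lv-i\nu|v|^2v$ with acceptable errors.

In the third term, $\sqrt\rho\,\Pi_N(\mu a)$ has norm $O(k^{1/2})$ and varies by $O(k^{1/2}\rho^{-1/2})$ over the averaging window. By (4.1) with $\eta$ doubled, $w(\cdot,0)$ is a pure first harmonic there, up to $O(\delta/k)$. The square of a first harmonic has no first harmonic. So this term contributes $O(\delta k^{-1/2})$. ∎

For $y\ge0$, and symmetrically for $y\le0$, let
$$\operatorname{osc}(\rho,y)^2=\int_0^1\Big(\big|v(y+\tfrac r{\sqrt\rho})-\tilde v(y)\big|^2+\big|\mathcal E(y+\tfrac r{\sqrt\rho})\big|^2\Big)dr .$$
Then $\|\operatorname{osc}\|+\|\operatorname{osc}\|_*+\|v-\tilde v\|_*\lesssim\delta$. Average (4.2) and move the derivatives onto $\phi$. This gives
$$|D\tilde v|+\big|\dot{\tilde v}+i\nu|\tilde v|^2\tilde v\big|\lesssim\operatorname{osc},\tag{4.3}$$
and the same bound holds after applying any power of $D$. Hence
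$$\|v\|_*\lesssim\min\{1,\delta\log\rho\}.\tag{4.4}$$
Applying $J$, we find on $0\le\pm y\le3$ that
$$D\gamma\in\delta S^2,\qquad\dot\gamma+i\nu|\gamma|^2\gamma\in\delta S^2,\qquad w-2\operatorname{Re}(e^{i\rho}\gamma)=O(\delta)\text{ in both norms}.\tag{4.5}$$

## 5. The linearized flow

Near $\pm y_0$ the amplitude is not small, so Gronwall's inequality would lose a large power of $\rho$. The next lemma avoids that loss.

**Lemma 4.** Let $\tilde Pz=\rho^{-1}\mathsf qz+G$ for $2\le\rho_1\le\rho\le\rho_2\le R$, where $\mathsf q=3bw^2+O(\delta)$. Then
$$E_{\rho_2}[z]\lesssim(\rho_2/\rho_1)^{1/16}E_{\rho_1}[z]+\int_{\rho_1}^{\rho_2}(\rho_2/\rho)^{1/16}\|G\|_{\Sigma_\rho}d\rho .$$

*Proof.* Multiply $\gamma$ by $\chi_0(2\upsilon)$. By (B1) and (4.5) we still have $\dot\gamma+i\nu|\gamma|^2\gamma=O(\delta)$, and $D^j\gamma=O(\delta+\rho^{-1/2})$ for $j\ge1$.

By Duhamel's formula it suffices to prove the bound with exponent $1/20$, for $G=0$, large $\rho$, and $\mathsf q=2\nu(2\operatorname{Re}e^{i\rho}\gamma)^2$. We correct the energy near $y_0$. The correction near $-y_0$ is added in the same way.

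Write $E=E_\rho[z]$ and use the inner product of $L^2(dy)$. Put
$$\psi=\chi_0(y-y_0)\sqrt{\rho m_+\cosh y}\,z,\quad\zeta=\tfrac12e^{-i\rho}(\psi-i\psi_\rho),\quad\xi=\bar\gamma\zeta=\xi_1+i\xi_2,\quad\Xi=\bar\gamma e^{-i\rho}\psi .$$
Let $n=-D^2/2$, so that $\dot n=-n$. Then $\|\zeta\|_2\lesssim E$, and
$$\dot\zeta=i(n-\mathsf q/2)(\zeta+e^{-2i\rho}\bar\zeta)+O_{\langle D\rangle L^2}(\rho^{-1/2}E).$$

We write $\approx$ for equality up to $O((\delta+\rho^{-1/2})E^2)$ and up to the dot derivative of a quantity of size $O(E^2/\rho)$. The constants hidden in $\approx$ may depend on the multipliers used. Commutators of $\gamma$ with the multipliers below have norm $O(\|D\gamma\|_\infty)$, so they contribute terms that are $\approx0$.

The energy identity gives $(E^2)^\cdot=2\rho\int m\mathsf qzz_t\,dy$. Integrating by parts in $y$ and $\rho$,
$$(E^2)^\cdot\approx\int\mathsf q\,\partial_\rho(\psi^2)\approx-\int\mathsf q_\rho\psi^2\approx-8\nu\operatorname{Im}\int\Xi^2 .$$

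Let $f(n)$ be a smooth compactly supported multiplier. At bounded frequencies $\partial_\rho\zeta=O(E/\rho)$, so terms carrying a nonzero power of $e^{2i\rho}$ are $\approx0$. The averaged equations are $\dot\zeta=in\zeta-i\nu(2|\gamma|^2\zeta+\gamma^2\bar\zeta)$ and $\dot\xi_1=-n\xi_2$. Hence $\operatorname{Im}\int\Xi f\Xi\approx2\langle\xi_1,f\xi_2\rangle$, and
$$\langle\zeta,f\zeta\rangle^\cdot\approx-\langle\zeta,nf'\zeta\rangle-4\nu\langle\xi_1,f\xi_2\rangle,\qquad\langle\xi_1,f\xi_1\rangle^\cdot\approx-\langle\xi_1,nf'\xi_1\rangle-2\langle\xi_1,nf\xi_2\rangle .$$

Fix a small $\theta>0$. Let $\chi_1(n)$ be a cutoff at scale $1/\theta$, equal to $1$ on $[0,1/\theta]$ and $0$ beyond $2/\theta$. Define a weight $\omega(n)\ge1$ by
$$\omega(0)=1,\qquad n\omega'/\omega=\theta^{-3}\chi_2-\theta\chi_3 .$$
Here $\chi_2,\chi_3\in C_c^\infty((0,\infty);[0,1])$ and $\chi_2=1$ on $[\theta^2,2/\theta]$. The support of $\chi_3$ lies to the right of that of $\chi_2$, and $\chi_3$ is chosen so that $\omega=1$ for large $n$.

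Put $j=\omega(1-\chi_1)/n$ and $I=\operatorname{Re}\int\xi\,j\xi$. We have $\dot\xi=in\Xi+{}$(terms of order zero), and $\xi=\Xi-\frac i2\Xi_\rho+O(E/\rho)$. Since $j\le\theta\omega$,
$$\dot I\approx-2\operatorname{Im}\int\Xi\,\omega(1-\chi_1)\Xi-\operatorname{Re}\int\xi\,nj'\xi+O\big(\theta\langle\zeta,\omega\zeta\rangle\big).$$
Here and below, displayed constants do not depend on $\theta$. Define
$$\tilde E^2=E^2+4\langle\zeta,(\omega-1)\zeta\rangle+\theta^{-1}\langle\xi_1,\omega\chi_1\xi_1\rangle-4\nu I .$$
This is comparable to $E^2+\langle\zeta,\omega\zeta\rangle+\theta^{-1}\langle\xi_1,\omega\chi_1\xi_1\rangle$. Adding the identities above,
$$\begin{aligned}(\tilde E^2)^\cdot\approx{}&-4\langle\zeta,n\omega'\zeta\rangle-16\nu\langle\xi_1,\omega\chi_1\xi_2\rangle+O(\theta\tilde E^2)\\&-\theta^{-1}\langle\xi_1,n(\omega\chi_1)'\xi_1\rangle-2\theta^{-1}\langle\xi_1,n\omega\chi_1\xi_2\rangle+4\nu\operatorname{Re}\int\xi\,nj'\xi .\end{aligned}$$

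The second term is $O(\sqrt\theta\,\tilde E^2)$ by Cauchy–Schwarz. Since $\omega'\chi_1\ge0$, the second line is at most $C\langle\zeta,\omega(\theta+\theta^{-2}\chi_2)\zeta\rangle$, up to commutators. The first term absorbs the part containing $\chi_2$.

So $(\tilde E^2)^\cdot\le C\sqrt\theta\,\tilde E^2$ modulo $\approx$. Choose $\theta$ small, and then $\delta$ small and $\rho$ large. ∎

## 6. The boost estimate

Let $\mathcal T=2\partial_t+\sqrt3\partial_x=\cosh\upsilon\,\partial_\rho+\rho^{-1}\sinh\upsilon\,\partial_y$ for $y>0$. Note that $\mathcal Ts=0$.

**Lemma 5.** On $\{y\ge0,\ \lambda\ge10\}$, the functions $D\mathsf a$, $\sqrt\rho\,\partial_\rho\mathsf a$ and $\rho\mathcal T\mathsf a$ lie in $\delta S^2$. Also
$$\|w(\cdot,0)-2\operatorname{Re}(e^{i\rho}\mathsf a_0)\|_{L^2(T/2,T)}\lesssim\delta T^{1/4}\qquad(T\le R).$$

*Proof.* Put $\ell=T^{1/4}$ and $\phi_\ell=\ell^{-1}\phi(|x|/\ell)$. For $\ell^2\le t\le T$ let $f(t)=\sqrt t\int m_\infty U\phi_\ell\,dx$. We use the identity $\partial_xU_1=(z_1-x\partial_tU_1)/t$, together with (3.2) and (3.4).

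First, $f(t)-w(t,0)$ is an average over $0<x<\ell$ of
$$t^{-1/2}\int_0^x\big[(mz_1)(t,x')-(mz_1)(t,-x')\big]dx'+O(\delta\ell^2/t+\delta t^{-1/4}).$$
Second, the coefficients $p$ and $a$ are negligible on the support of $\phi_\ell$, and $\int|U_2\phi_\ell''|\lesssim\delta t^{-3/2}$. So (2.1) gives
$$f''+f=-t^{-1/2}\int mz_1\phi_\ell'\,dx+O(\delta/t).$$
Since $\phi_\ell'$ is odd, the bound on $Y$ in (B3) applies to both expressions. On a dyadic block $t\simeq T'\in[\ell^2,T]$ it gives
$$\|f-w(\cdot,0)\|_{L^2}+\ell^2\|f''+f\|_{L^2}\lesssim\delta\big(\ell^{3/2}T'^{-1/4}+T'^{1/4}\big).$$
The sum over all blocks is $O(\delta T^{1/4})$.

Put $f_1=\frac12e^{-it}(f-if')=O(\delta)$. Then $w(t,0)-2\operatorname{Re}(e^{it}f_1)$ and $\sqrt T f_1'$ are $O(\delta T^{1/4})$ in $L^2(\sqrt T,T)$. So a backward average of $e^{-it}w(t,0)$ at scale $\sqrt T$, with smooth kernel $\tilde\phi$, equals $f_1\int\tilde\phi+O_{L^2}(\delta T^{1/4})$.

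The derivatives of $\mathsf a$ in the statement, and all higher ones, are combinations of such averages with $\int\tilde\phi=0$. Since $ds\simeq\rho\,dy$, both claims follow. ∎

**Lemma 6.** Let $\mathcal Q=2\nu\rho^{-1}(2\operatorname{Re}e^{i\rho}\gamma)^2$, $\Box=\partial_t^2-\partial_x^2$ and $\mathcal B=\delta^2\rho^{-1/2}\lambda^{-1}$. Then $\mathcal R_\pm=(\Box+1-\mathcal Q)\mathcal U_\pm$ is a finite sum of terms $e^{i(\Phi+2j\rho)}\rho^{-1}\mathcal BS^2$. In particular $\|Z\mathcal R_\pm\|\lesssim\delta^2/\rho$.

*Proof.* Take $y>0$ and $\lambda\ge10$, where $\lambda^{-1}\in S^2$. We have $D\Theta\in\lambda^{-1}S^\infty$. By (4.5), $(|\gamma|^2)^\cdot\in\delta S^2$. Hardy's inequality $\|\int_\lambda^\infty f\,d\lambda'/\lambda'\|_2\le2\|f\|_2$ therefore gives
$$\dot\Theta\in\delta S^2 .\tag{6.1}$$
Also $\rho\mathcal T\Theta=-2\nu|\gamma|^2+\cosh\upsilon\,\dot\Theta$. With Lemma 5 we get
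$$B\in\mathcal BS^\infty,\qquad DB,\ \ \sqrt\rho\,\partial_\rho B,\ \ \rho\Box B,\ \ \rho\mathcal TB+2i\nu|\gamma|^2B\ \in\mathcal BS^2,\qquad\dot B\in\lambda\mathcal BS^\infty .$$
Thus $(\Box+1)(Be^{i\Phi})=e^{i\Phi}(2i\mathcal TB+\Box B)$ cancels the contribution of the non-oscillating part of $\mathcal Q$, up to an acceptable error.

On the phases $\Phi\pm2\rho$, the principal symbol of $\Box+1$ is $-4(1\pm\cosh\upsilon)$. By the choice of $c_\pm$, these terms cancel the contribution of the oscillating part of $\mathcal Q$.

Finally $c_\pm\in\lambda^{-2}S^\infty$, and the transport operators of these phases cost at most $\lambda/\rho$ on $c_\pm B$. So all remaining terms lie in $\rho^{-1}\lambda^{-1}\mathcal BS^\infty$. The last claim holds because $Z$ costs $\sqrt\rho\,\lambda$. ∎

**Proposition 7.** $E_\rho[z_1]+Y_\rho[z_1]\lesssim\delta\rho^{1/8}+\delta^2\rho^{1/4}$.

*Proof.* Derivatives of $\chi(\rho/100)$ contribute $O(\delta^2)$ on a compact set, and we suppress this cutoff. For $|y|\le1$,
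$$\mathcal U_\pm=\Gamma_\pm\rho^{-1}\mathsf a_0^2e^{i\Phi}+O(\delta^2t^{-3/2}\langle x\rangle^2),$$
and the same holds for derivatives. Since $P(e^{2it}\psi_2)=e^{2it}a$ and $P\psi_0=a$,
$$PU_2=\chi_0\,a\rho^{-1}(2\operatorname{Re}e^{i\rho}\mathsf a_0)^2+\mathcal R_0+\sum_\pm\chi(\pm x)\,2\operatorname{Re}(\mathcal Q\,\mathcal U_\pm+\mathcal R_\pm),$$
where $|\mathcal R_0|+|\partial\mathcal R_0|\lesssim\delta^2t^{-3/2}\langle x\rangle^{-\infty}$. Let $F_0$ be $aU^2$ minus the first two terms on the right. By (2.2), $\tilde Pz_1=3bU^2z_1+G_2+G_3$, where
$$G_2=3bU^2ZU_2-Z\sum_\pm\chi(\pm x)\,2\operatorname{Re}(\mathcal Q\,\mathcal U_\pm+\mathcal R_\pm),\qquad G_3=ZF_0+tb'U^3-2(xp)'\partial_tU_1 .$$

Up to $O(\delta^2\rho^{-1}\langle x\rangle^{-\infty})$, the term $G_2$ consists of $(2\nu U^2-\mathcal Q)Z\mathcal U_\pm$, $(Z\mathcal Q)\mathcal U_\pm$ and $Z\mathcal R_\pm$. By (3.2), (4.5) and Lemma 6, $\|G_2\|_{\Sigma_\rho}\lesssim\delta^2\rho^{-3/4}$.

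For $G_3$, the region outside $|y|\le\frac12$ is negligible. On a dyadic block $t\simeq T$ we estimate its three terms.

- By (3.4), (B3) and Lemma 5, $\|\langle x\rangle^2ZF_0\|_{L^2L^2}\lesssim\delta^2T^{1/4}$. Its mean is $\int x\,\partial_tF_0\,dx=O(\delta^2/t)$.
- The term $tb'U^3$ is $O(\delta^3t^{-1/2}\langle x\rangle^{-\infty})$. It contributes $O(\delta^3T^{1/4})$.
- The last term has weighted $L^2$ norm $O(\delta)$. Its mean is $2\int xp\,\partial_t\partial_xU_1\,dx$.

To bound this last mean, use $t\partial_t\partial_xU_1=\partial_tz_1-\partial_xU_1-x\partial_t^2U_1$. The formulas for $\partial_tZU$ and $\partial_xZU$, together with (2.1), give $|U_{tt}|\lesssim t^{-1}|\partial ZU|+|U|+|\partial U|$ for $|y|\le1$. So the mean is $O(\delta T^{-1/4})$ in $L^2_t$, and hence $O(\delta)$ in $L^{4/3}_t$.

In $\Omega_2$ the term $3bU^2z_1$ is $O(\delta)$ in $L^1L^2$, by Lemma 1. Let $z'$ solve the equation with this term deleted for $\rho\ge2$. Lemma 2 gives $E_\rho[z']\lesssim\delta\log\rho+\delta^2\rho^{1/4}$.

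Lemma 4, applied to $z_1-z'$ with source $3bU^2z'$, now bounds $E_\rho[z_1]$. Then Lemma 2, applied to the full equation, bounds $Y_\rho[z_1]$. ∎

## 7. Away from the three rays

**Proposition 8.** We have $|w|+|v|\lesssim\delta$ where $|\upsilon|\ge\frac14$, and
$$\|w(\rho)\|_*\le C\delta+4\max_\pm\sup_{\rho'\le\rho}|v(\rho',\pm y_0)| .\tag{7.1}$$

*Proof.* Fix $(\rho,y)$. Put $d=\min\{1,\operatorname{dist}(y,\{0,\pm y_0\})\}$ and $\Lambda=d\sqrt\rho$. We claim that for large $\Lambda$,
$$\sqrt{\cosh y}\,\operatorname{osc}(\rho,y)\lesssim\delta\Lambda^{-c}.\tag{7.2}$$

Let $|h|\lesssim\rho^{-1/2}$ and $\rho_1=\rho/\sqrt\Lambda$. On $[\rho_1,\rho]$ consider $f=\chi_0(2(\cdot-y)/d)\,\Delta_hU$. On its support $|x|\gtrsim\sqrt\rho$, so the Schwartz coefficients are negligible.

By (3.3), $f$ solves an equation as in Lemma 4, whose source $G$ is the commutator with the cutoff. By (B3) and (3.2),
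$$\|G\|_{\Sigma_{\rho'}}\lesssim\delta\rho'^{-3/2}d^{-1/2},\qquad E_{\rho_1}[f]\lesssim\delta|h|\rho_1^{1/4}+\delta(\rho_1d)^{-1/2}.$$
The last two terms come from $U_1$ and $U_2$ respectively. Lemma 4 gives $\rho^{1/4}\|f\|_{\Sigma_\rho}\lesssim\delta\Lambda^{1/32-1/8}$. Since $v$ is an average of $w$, this and (4.2) prove (7.2).

By (4.3) and (7.2), $\sqrt{\cosh y}\,|\tilde v(\cdot,y)|$ changes by $O(\delta)$ after time $Cd^{-2}$. Up to that time there are two cases. If $d\ge\frac14$, this quantity is $O(\delta)$. Otherwise $\tilde v$ is within $O(\delta)$ of the value of $v$ on the nearest of the three rays. Finally $|v(\rho,0)|\lesssim\delta$ by (B2). ∎

## 8. The threshold

**Proposition 9.** There is $A=O(\delta)$ on $[\rho_*,R]$ which satisfies (1.2) with $\delta$ in place of $\varepsilon$, and
$$v(\rho,0)=A+O(\kappa|A|^5+\delta\rho^{-c}).$$

*Proof.* Here we put $\sigma=\sqrt\rho\,y$ and drop the weight $\cosh y$ from $\|\cdot\|$. Fix $\rho_2\le R$ and put $\rho_1=\rho_2^{1-\eta}$.

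**Step 1: a linear bound.** Let $\dot r+\frac i{2\rho}Lr=G$, where $G$ has a jump $[G]$ at $y=0$. After the splitting (3.1), $r_y$ solves a free Schrödinger equation. Its source is an $L^2$ function plus a multiple of $[G]$ times a Dirac mass.

The propagator from $\rho'$ to $\rho''$ has kernel $O(|1/\rho'-1/\rho''|^{-1/2})$. So on a dyadic block at $T$, the Dirac mass contributes $O(T^{1/4}\sup|[G]|)$ to $\|r_y\|_{L^2}$. Summing over blocks,
$$\|Dr(\rho)\|\lesssim(\rho_1/\rho)^{1/5}\|Dr(\rho_1)\|+\sup_{\rho_1\le\rho'\le\rho}(\rho'/\rho)^{1/5}\big(\|DG\|+|[G]|\big)(\rho'),\tag{8.1}$$
where $DG$ is taken on $y\ne0$.

**Step 2: an exact model.** Let $\mathcal N(q)=|q|^2q\,\chi_0(|q|/\sqrt\delta)$, and solve
$$\dot q+\frac i{2\rho}Lq=-i\nu\mathcal N(q),\qquad q(\rho_1)=\chi_0(y)v(\rho_1).$$
Since $|\mathcal N'|\lesssim\delta$ and $|\mathcal N|\lesssim\delta^{3/2}$, (8.1) gives $X:=\|Dq\|\lesssim\delta$.

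By Proposition 8, $\mathcal N(v)=|v|^2v$ for $|y|\le1$. The $L^2$ estimate for $\chi_0(2y)(v-q)$ and (4.2) give, on $[\rho_1,\rho_2]$,
$$\|\chi_0(2y)(v-q)\|_{L^2(dy)}\lesssim\delta(\rho_2/\rho_1)^{C\delta}\rho_1^{-1/4-\eta/2}\lesssim\delta\rho_2^{-1/4-\eta/8}.$$
By interpolation, $|v-q|\lesssim\delta\rho_2^{-c}$ for $|y|\le\frac14$.

Let $F(\sigma)=\int_\sigma^\infty e^{-ir^2/2}dr$, which is $O(\langle\sigma\rangle^{-1})$ for $\sigma\ge0$. Define
$$\mathcal M(f)=(e^{-iL/2\rho}f)(0)=\sum_\pm m_\pm\Big[f(0\pm)+\frac1{F(0)}\int_0^\infty F(\sigma)\,\partial_\sigma\big(f(\pm\sigma)\big)d\sigma\Big].$$
Put $A=\mathcal M(q)$. Then
$$\dot A=-i\mathcal M(\nu\mathcal N(q)),\qquad|q-A|\lesssim X\langle\sigma\rangle^{1/2},\qquad|A|\lesssim\delta .$$
Also $|\mathcal N'(q)-\mathcal N'(A)|\lesssim|A|\min\{1,X\langle\sigma\rangle^{1/2}\}+\min\{1,X^2\langle\sigma\rangle\}$. Therefore
$$\|\langle\sigma\rangle^{-1}(\mathcal N'(q)-\mathcal N'(A))\|\lesssim|A|X^{2/3}+X\lesssim|A|^3+X .\tag{8.2}$$

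**Step 3: first order.** Let $e=\delta(\rho_1/\rho)^{1/25}$ and $A^*=e+\sup_{\rho_1\le\rho'\le\rho}(\rho'/\rho)^{1/25}|A(\rho')|$. By (8.1), $X\lesssim e+\kappa A^{*3}$, since there is no jump when $\kappa=0$.

Hence $|\dot A|\lesssim\delta A^*$, and integrating backward gives $A^*\lesssim|A|+e$. If $\kappa=0$, we already have $\dot A=-i\nu_0|A|^2A+O(e)$ and $q(0)=A+O(e)$.

**Step 4: second order.** Suppose $\kappa>0$. Let $h(0)=0$ and $h'=2e^{i\sigma^2/2}F$, so that $h''-i\sigma h'=-2$. The function $\mathsf h=(\nu-\nu_0)h(|\sigma|)$ satisfies the matching conditions for $L$, and
$$\dot{\mathsf h}+\frac i{2\rho}L\mathsf h=-i(\nu-\nu_0).$$
So $r=q-|A|^2A\,\mathsf h$ has the source
$$G=-i\nu\mathcal N(q)+i(\nu-\nu_0)|A|^2A-(|A|^2A)^\cdot\,\mathsf h .$$
By (8.2), $\|DG\|+|[G]|\lesssim\delta\|Dr\|+A^{*5}+e$. Then (8.1) gives $\|Dr\|\lesssim|A|^5+e$.

Since $\sum m_\pm(\nu_\pm-\nu_0)=0$, it follows that $q(0)=A+O(|A|^5+e)$. In $\mathcal M(\nu\mathcal N(q))$ we replace $\mathcal N'(q)$ by $\mathcal N'(A)$, using (8.2). As $\sum m_\pm\nu_\pm(\nu_\pm-\nu_0)=\kappa$, we get
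$$\dot A=-i\nu_0|A|^2A-i\kappa(2I_1+I_2)|A|^4A+O(|A|^6+e),$$
where $I_1=F(0)^{-1}\int_0^\infty Fh'$ and $I_2=F(0)^{-1}\int_0^\infty F\bar h'$.

Rotate the contour by $-\pi/4$, and use $\frac{\sqrt\pi}2\operatorname{erfc}x=x\int_1^\infty e^{-x^2r^2}dr$. This gives
$$I_1=-2i\sqrt\pi\int_0^\infty e^{x^2}\operatorname{erfc}(x)^2dx=-2i\int_1^\infty\!\!\int_1^\infty\frac{dr\,dr'}{(r^2+r'^2-1)^{3/2}}=-2i\log2 .$$
Since $F\bar h'=-(F^2)'\bar F$, integration by parts gives $I_2=|F(0)|^2-\frac12I_1=\frac\pi2+i\log2$. So $i(2I_1+I_2)=3\log2+\frac{i\pi}2$.

**Step 5: patching.** Take $\rho_2=\min\{2^j,R\}$ and use the resulting function $A$ on $[\rho_2/4,\rho_2]$, where $e\lesssim\delta\rho^{-c}$. We have
$$|\mathcal M(f)|\lesssim\Lambda\sup_{|\sigma|\le\Lambda}|f|+\Lambda^{-1/2}\|Df\|\qquad(\Lambda\ge1).$$
By Step 2, consecutive functions $A$ therefore differ by $O(\delta\rho^{-c})$ on their overlap. Glue them with a partition of unity in $\log\rho$. ∎

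We record some consequences. Write (1.2) as $\dot A=-(\mathsf d+i\mathsf f)A+O(\delta\rho^{-c})$, where
$$\kappa|A|^4\le\mathsf d\lesssim\kappa|A|^4,\qquad\mathsf f=\nu_0|A|^2+\tfrac\pi2\kappa|A|^4+O(\kappa|A|^5).$$
Then, for $\rho\ge\rho'$ and some constant $A_\infty$,
$$|A(\rho)|\le|A(\rho')|+C\delta\rho'^{-c},\qquad\int\kappa|A|^5\frac{d\rho}\rho\lesssim\delta,\qquad A=A_\infty e^{-\int_{\rho_*}^\rho(\mathsf d+i\mathsf f)\frac{ds}s}+O(\delta\rho^{-c}).\tag{8.3}$$
Also $|A|^2$ has total variation $O(\delta^2)$.

Now fix $\rho_1$ so large that $C\delta\rho_1^{-c}$ is a small multiple of $\varepsilon$. For $t\le\rho_1+2\pi$, $u$ differs from the linear solution $u_{\rm lin}$ by $O_{\rho_1}(\varepsilon^2)$. So, up to a small multiple of $\varepsilon$,
$$2\varphi(0)|A(\rho_1)|=\max_{\rho_1\le t\le\rho_1+2\pi}\sqrt t\,|u_{\rm lin}(t,0)| .\tag{8.4}$$
The linear dispersive estimate [1, §2.3] gives $|u_{\rm lin}|\lesssim\varepsilon t^{-1/2}$. Hence $|A|\le C_0\varepsilon$ for $\rho\ge\rho_1$, where $C_0$ depends only on $V$. Consequently
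$$\int_{\rho_*}^R|A|^2\frac{ds}s\le C_0^2K+1 .\tag{8.5}$$

## 9. The resonant rays

**Proposition 10.** $|v(\rho,\pm y_0)|=\mathcal A_\pm(\Psi_\pm(\rho))+O(\delta)$, with $\Psi_\pm$ as in part (c) of the Theorem.

*Proof.* We treat $+y_0$ and drop the subscript on $\nu$, $g$ and $\Psi$. Put $\tau=\log\rho$, $\sigma=\sqrt\rho(y-y_0)=-\lambda$, and
$$\mathsf J(f)=\begin{pmatrix}0&f\\-\nu\bar f&0\end{pmatrix},\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$

**Step 1: the boundary system.** Let
$$s\,\partial_s\mathsf S=-\mathsf J(\sqrt3\,\Gamma_+A(s)^2)\,\mathsf S,\qquad\mathsf S(\rho_*)=I .$$
By (8.3), $A^2=|A|^2e^{-2i\vartheta}+O(\delta^2s^{-c})$ with $\dot\vartheta=\mathsf f$. Up to an error of integral $O(\delta)$, the matrix $e^{i\vartheta\sigma_3}\mathsf S$ has generator $|A|^2\mathsf K$, where
$$\mathsf K=i\big(\nu_0+\tfrac\pi2\kappa|A|^2\big)\sigma_3-\mathsf J(\sqrt3\,\Gamma_+),\qquad\mathsf K^2=-\big[(\nu_0+\tfrac\pi2\kappa|A|^2)^2+g\nu_0^2\big]I .$$

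If $g>-1$, then $\mathsf K$ has distinct imaginary eigenvalues, and its eigenvectors have total variation $O(\delta^2)$. We diagonalize it, and let $\sqrt{1+g}\,\Psi$ be the integral of $|A|^2\sqrt{\det\mathsf K}$.

If $g\le-1$, then $K<\infty$. By (8.5) we may drop the term $\kappa|A|^2$ from $\mathsf K$.

In both cases $\mathsf S^{\pm1}$ is bounded, and
$$|\mathsf S_{12}(\sqrt\rho)|=\frac{\sqrt3|\Gamma_+|}{|\nu_0|}\Big|\frac{\sin(\sqrt{1+g}\,\Psi)}{\sqrt{1+g}}\Big|+O(\delta).\tag{9.1}$$

**Step 2: the form of $v$.** We work in the window $|\sigma|\le10\rho^{\eta/2}$. There $\Phi-\rho=\sigma^2/2+O(\sigma^4/\rho)$. We may redefine $s=\sqrt\rho\,\lambda/\sqrt3$, with relative error $O(\lambda^2/\rho)$. We claim that $v=v_1+v_2$, where
$$v_2=\sqrt3\,\Gamma_+\mathsf a^2\frac{\chi(\lambda)}\lambda e^{i\Theta+i\sigma^2/2},\qquad\|\partial_\sigma v_1\|_{L^2_\sigma}+\|v_1-\gamma\|_{L^2_\sigma}\lesssim\delta .$$

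Indeed, $w_1$ contributes only to $v_1$. So does the correction $c_-$, whose derivative is $O(\delta^2\lambda^{-2})$, and the correction $c_+$ is smaller still. The averaging in the definition of $v$ changes the derivative of the main term by $O(\delta^2\langle\lambda\rangle/k)$. This is $O(\delta^2)$ in $L^2$ of the window.

By Proposition 9,
$$\mathsf a^2=A(s)^2+O(\mathsf e(s)+\delta/\lambda),\qquad\mathsf e(s)=\kappa|A(s)|^5+\delta s^{-c},\qquad\int\mathsf e\,\frac{ds}s\lesssim\delta .$$

**Step 3: the connection.** In the variables $(\tau,\sigma)$, equation (4.2) reads
$$v_\tau+\tfrac\sigma2v_\sigma+\tfrac i2v_{\sigma\sigma}+i\nu|v|^2v=\mathcal E .$$
Put
$$\mathsf U=\mathsf J(e^{-i\sigma^2/2}v),\qquad\mathsf V=\mathsf J(-\tfrac i2e^{-i\sigma^2/2}v_\sigma)-\tfrac{i\nu}2|v|^2\sigma_3 .$$
A direct computation gives
$$\mathsf U_\tau-\mathsf V_\sigma+[\mathsf U,\mathsf V]=\mathsf J(e^{-i\sigma^2/2}\mathcal E).\tag{9.2}$$
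Let $\mathsf T_\tau(\sigma,\sigma')$ be the transfer matrix of $\partial_\sigma-\mathsf U$ from $\sigma'$ to $\sigma$.

For $\sigma<0$ we compare with $\mathsf F=e^{i\Theta\sigma_3/2}\mathsf S(s)$, which satisfies
$$d\mathsf F=\big[\tfrac i2\sigma_3\,d\Theta-\mathsf J(\sqrt3\,\Gamma_+A^2e^{i\Theta})\,d\log s\big]\mathsf F,\qquad d\log s=\frac{d\tau}2+\frac{d\sigma}\sigma .$$
By the definition of $\Theta$,
$$\Theta_\sigma=\frac{2\nu|\gamma|^2}\sigma\big(1+O(\lambda^2/\rho)\big),\qquad\Theta_\tau=\dot\Theta-\tfrac\sigma2\Theta_\sigma .$$

*Transport in $\sigma$.* Let $|\sigma|\ge\Lambda_*$, a large constant. Change gauge by $I+\mathsf J(ie^{-i\sigma^2/2}v_1/\sigma)$. Then $\mathsf U$ becomes
$$\frac{i\nu|v_1|^2}\sigma\sigma_3+\mathsf J(e^{-i\sigma^2/2}v_2)+\mathsf R(\sigma,v_1)+O\Big(\frac{|\partial_\sigma v_1|}{|\sigma|}+\frac{\delta^2}{\sigma^2}\Big).\tag{9.3}$$
Here $\mathsf R(\sigma,0)=0$, and $\mathsf R(\sigma,\cdot)$ has Lipschitz constant $O(\sigma^{-2})$.

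Consider a segment in $|\sigma|\ge\Lambda\ge\Lambda_*$. On the left, transport along it agrees with that of $\mathsf F$. On the right it agrees with a diagonal unitary matrix. In both cases the error is
$$O\Big(\delta\Lambda^{-1/2}+\|v\|_*\Lambda^{-1}+\int\mathsf e\,\frac{ds}s\Big),\tag{9.4}$$
with the integral taken along the segment. In particular, all the matrices $\mathsf T_\tau$ in the window are bounded.

*Transport in $\tau$.* We have $v_\sigma=i\sigma v_2+O_{L^2_\sigma}(\delta)$. By (6.1), $\mathsf V=\mathsf F_\tau\mathsf F^{-1}+O_{L^2_\sigma}(\delta)+O(\mathsf e)$ on the left. On the right, $\mathsf V$ is imaginary diagonal up to $O_{L^2_\sigma}(\delta)$.

For each large integer $n$, choose $\Lambda_n\in[e^{\eta n/2},2e^{\eta n/2}]$ by averaging. We can arrange that these $L^2$ errors have integral $O(\delta\Lambda_n^{-1/2})$ over $n\le\tau\le n+1$, $\sigma=\pm\Lambda_n$.

**Step 4: a staircase.** Put
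$$\mathsf N(\tau,\Lambda)=\mathsf F(\tau,-\Lambda)^{-1}\mathsf T_\tau(-\Lambda,\Lambda).$$
At a fixed large $n_0$ we have $\mathsf N(n_0,\Lambda_{n_0})=I+O(\delta)$. Now move along
$$(n,\Lambda_n)\to(n+1,\Lambda_n)\to(n+1,\Lambda_{n+1}).$$
The curvature (9.2) has integral $O(\delta e^{-\eta n/4})$ over $[n,n+1]\times[-\Lambda_n,\Lambda_n]$. So by Step 3, each move multiplies $\mathsf N$ on the right by a diagonal unitary matrix, up to an error.

These errors sum to $O(\delta)$. This follows from (4.4), (9.4) and the bounded overlap of the ranges $s\simeq e^{(1+\eta)n/2}$.

At the final time $\tau$, move in to $\Lambda'=\min\{\delta^{-1},\rho^{\eta/2}\}$. By (4.4), $\|v\|_*/\Lambda'\lesssim\delta$. There we also have $\mathsf S(s)=\mathsf S(\sqrt\rho)+O(\delta^2\log\Lambda')$. Hence
$$|\mathsf T_\tau(-\Lambda',\Lambda')_{12}|=|\mathsf S_{12}(\sqrt\rho)|+O(\delta).\tag{9.5}$$

**Step 5: the Landau–Zener formula.** Let $\mathsf T^0$ be the transfer matrix with $v$ replaced by the constant $v^0=v(\rho,y_0)$. For $|\sigma|\le\Lambda_*$ the two systems differ by $O(\delta)$.

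For $\Lambda_*\le|\sigma|\le\Lambda'$, use (9.3) for both systems and conjugate away the diagonal terms. The term $v_2$ has integral $O(\delta^2|\log\delta|)$. Since $|v_1-v^0|\lesssim\delta|\sigma|^{1/2}$, the two phases differ by $O(\delta|\sigma|^{1/2})$. So the conjugated remainders $\mathsf R$ differ by $O(\delta|\sigma|^{-3/2})$.

Thus the left side of (9.5) equals $\lim_{\Lambda\to\infty}|\mathsf T^0(-\Lambda,\Lambda)_{12}|+O(\delta)$.

The second component of the constant system solves $f''=i\sigma f'-\nu|v^0|^2f$. One solution is $f=e^{i\sigma^2/4}D_{-i\nu|v^0|^2}(e^{i\pi/4}\sigma)$, a parabolic cylinder function. By [18], $f'\to0$ and $|f|\to e^{\pi\nu|v^0|^2/4}$ as $\sigma\to+\infty$, while $|f|\to e^{-3\pi\nu|v^0|^2/4}$ as $\sigma\to-\infty$.

So $|\mathsf T^0_{22}|^2\to e^{-2\pi\nu|v^0|^2}$. Since $|\mathsf T^0_{22}|^2+\nu|\mathsf T^0_{12}|^2=1$,
$$\Big(\frac{1-e^{-2\pi\nu|v^0|^2}}\nu\Big)^{1/2}=|\mathsf S_{12}(\sqrt\rho)|+O(\delta).$$
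The left side is a bi-Lipschitz function of $|v^0|$ on bounded intervals. Inverting it and using (9.1) proves the proposition. ∎

## 10. Proof of the Theorem and the Corollary

**Choice of constants.** Let $M_1$ be the supremum of $\mathcal A_\pm(\Psi)$ over $0\le\Psi<2|\nu_0|(C_0^2K+1)$. It is finite in both cases of the Theorem. Put $M=8M_1+2$.

Let $\rho\ge\rho_0\ge\rho_*$. Lemma 3, Propositions 7 and 9, and (8.3) give
$$\rho^{-1/4}(E_\rho+Y_\rho)[z_1]\le C(\delta\rho_0^{-1/8}+\delta^2),\qquad|w(\rho,0)|+|w_\rho(\rho,0)|\le C(|v(\rho_0,0)|+\delta\rho_0^{-c}).$$
Choose $\rho_0$ so that $C\rho_0^{-c}$ and $C\rho_0^{-1/8}$ are at most $\frac14$.

By Lemma 1, for $\rho\le\rho_0$ the left sides of (B1)–(B3), and also $|v(\rho_0,0)|$, are $O_{\rho_0}(\varepsilon)$. Choose $C_1$ large and then $\varepsilon_0$ small. Then (B2) and (B3) improve by a factor of two. By Propositions 8 and 10 and (8.5), so does (B1).

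By Lemma 1 and the energy inequality, all the bootstrap quantities are finite and continuous in $\rho$. So (B1)–(B3) hold for every $R<T_\varepsilon$.

**The Theorem.** Parts (b) and (c) follow from Propositions 9 and 10 and (4.1).

For (a), note that $\mathcal A_\pm(\Psi_\pm)\lesssim\Gamma\min\{1,\varepsilon^2\log\rho\}$, that $\rho\le t$, and that $\sqrt t\,|u|\lesssim\|w\|_*$. Now use (7.1), and Lemma 1 in $\Omega_2$.

For (d), integrate (4.3) using (7.2). Interpolating (7.2) with the Hölder bound (3.3) shows that $v-\tilde v=O_y(\rho^{-c})$. ∎

**The Corollary.** By the local asymptotics of the linear flow [1, Corollary 2.17],
$$\sqrt t\,u_{\rm lin}(t,0)=\varepsilon\operatorname{Re}\Big(c_0e^{it}\int\varphi(f_0-if_1)\Big)+O(\varepsilon/t)$$
for a constant $c_0\ne0$. So (8.4) gives $|A(\rho_1)|\ge c_1\varepsilon$, with $c_1>0$ independent of $K$. In particular $A_\infty\neq0$ in (8.3).

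Suppose $K=\infty$. By (8.3), $|A|$ decays no faster than $\rho^{-C\delta^4}$, so the last error in (1.2) is eventually $o(|A|^5)$.

- If $\kappa=0$, then $|A|\to|A_\infty|$.
- If $\kappa>0$, then $A\to0$ and $(|A|^{-4})^\cdot\to12\kappa\log2$.

In both cases $\Psi_\pm\to\infty$, and (c) gives part 1.

Now suppose $g_+\le-1$, say. For any finite $K$ and small $\varepsilon$, (8.3) gives $|A|\ge c_1\varepsilon/2$ on $[\rho_1,T_\varepsilon)$. So $\Psi_+$ reaches a fixed multiple of $K$. Since $\mathcal A_+(\Psi)\to\infty$ as $\Psi\to\infty$ and $K$ is arbitrary, (c) gives part 2. ∎

## References

1. H. Lindblad, J. Lührmann, W. Schlag, A. Soffer, *On modified scattering for 1D quadratic Klein–Gordon equations with non-generic potentials*, arXiv:2012.15191.
2. H. Lindblad, J. Lührmann, A. Soffer, *Asymptotics for 1D Klein–Gordon equations with variable coefficient quadratic nonlinearities*, arXiv:2006.00938.
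3. P. Germain, F. Pusateri, *Quadratic Klein–Gordon equations with a potential in one dimension*, arXiv:2006.15688.
4. P. Germain, F. Pusateri, K. Z. Zhang, *On 1d quadratic Klein–Gordon equations with a potential and symmetries*, arXiv:2202.13273.
5. J. Lührmann, W. Schlag, *Asymptotic stability of the sine-Gordon kink under odd perturbations*, arXiv:2106.09605.
6. G. Chen, J. Lührmann, *Asymptotic stability of the sine-Gordon kink*, arXiv:2411.07004.
7. J. Lührmann, W. Schlag, *On codimension one stability of the soliton for the 1D focusing cubic Klein–Gordon equation*, arXiv:2302.05273.
8. J. M. Palacios, F. Pusateri, *Local energy control in the presence of a zero-energy resonance*, arXiv:2401.02623.
9. G. Chen, F. Pusateri, *On the 1d cubic NLS with a non-generic potential*, arXiv:2205.01487.
10. N. Polneau, *Long time behavior of small solutions of NLS with non-generic potentials in one dimension*, arXiv:2607.01509.
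11. P. Bizoń, T. Romańczukiewicz, *Radiation damping of the soliton internal mode in 1D quadratic Klein–Gordon equation*, arXiv:2603.18605.
12. J.-M. Delort, *Existence globale et comportement asymptotique pour l'équation de Klein–Gordon quasi linéaire à données petites en dimension 1*, Ann. Sci. École Norm. Sup. 34 (2001).
13. H. Lindblad, A. Soffer, *A remark on asymptotic completeness for the critical nonlinear Klein–Gordon equation*, Lett. Math. Phys. 73 (2005).
14. M. Ifrim, D. Tataru, *Global bounds for the cubic nonlinear Schrödinger equation (NLS) in one space dimension*, Nonlinearity 28 (2015).
15. V. E. Zakharov, A. B. Shabat, *Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media*, Soviet Phys. JETP 34 (1972).
16. C. Zener, *Non-adiabatic crossing of energy levels*, Proc. Roy. Soc. A 137 (1932).
17. P. Deift, E. Trubowitz, *Inverse scattering on the line*, Comm. Pure Appl. Math. 32 (1979).
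18. *NIST Digital Library of Mathematical Functions*, §12.9.
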